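\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\title{Rank and Determinants of Random Graph Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{ther}{Theorem}
\newtheorem{lem}[ther]{Lemma}
\newtheorem{prop}[ther]{Proposition}
\newtheorem{cor}[ther]{Corollary}
\newtheorem{defi}[ther]{Definition}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\maketitle

\section*{Abstract}

Let $A$ be a matrix over the group algebra of a free group, and let $A_n$ be obtained by substituting independent random $n\times n$ permutation matrices for the generators. Adjacency matrices of random lifts arise in this way. We determine, for every $A$, whether the ``new'' part of $A_n$ has the largest possible rank with probability tending to $1$. There are exactly two obstructions: a factor $w-\zeta$, with $w$ a word and $\zeta$ a root of unity, and a parity obstruction of the kind seen in skew-symmetric matrices. This extends to all matrices the invertibility theorem of Huang and M\'esz\'aros for random regular graphs.

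Suppose that $A$ has algebraic entries and at most one obstructing factor. We show that the non-zero singular values of $A_n$ are at least $n^{-O(1)}$, and that their product grows at the rate given by the Fuglede--Kadison determinant. So L\"uck's determinant approximation holds for these matrices along random lifts. Some hypothesis is needed: the approximation fails, with probability bounded away from zero, for an explicit $5\times5$ integer matrix.

The main tool is a structure theorem for approximate kernel vectors. Unless they come from a word, their entries at a random vertex satisfy no algebraic relations except the forced linear ones.

\section{Introduction}

Let $\F$ be the free group on $g_1,\ldots,g_k$, and let $\sigma_1,\ldots,\sigma_k\in S_n$ be independent and uniformly random. The rule $xg_i=\sigma_i(x)$ defines a right action of $\F$ on $[n]$. The graph with an edge $(x,i)$ from $x$ to $xg_i$ is a random $n$-lift of a bouquet. Fix a matrix $A=\sum_w A_w w$ over $\C\F$, not necessarily square. It acts on vector-valued functions on $[n]$ by
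\[ (A_nv)(x)=\sum_w A_w\,v(xw). \]
On constant functions this is the ``old'' matrix $A(1)=\sum_w A_w$. We write $A_n^0$ for the ``new'' part, which acts on functions of mean zero.

Both subjects of Linial and Puder's paper \cite{LP} are special cases. Let $A_G$ be the adjacency matrix of a graph $G$ whose edges are labelled by the generators. Then the kernel of $(A_G-\lambda)_n^0$ consists of the new $\lambda$-eigenfunctions of a random lift of $G$. For $A=1-w$, the dimension of $\ker A_n$ is the number of cycles of $w(\sigma_1,\ldots,\sigma_k)$.

The \emph{largest} singular value of $A_n^0$ is by now understood. Bordenave and Collins \cite{BC} showed that it tends to the norm of $A$ on $\ell^2(\F)$, which settled the conjecture of Friedman studied in \cite{LP}. We study the \emph{smallest} singular values. When $0$ lies in the spectrum of $A$, convergence of norms does not even tell us whether $A_n^0$ is invertible.

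Let $\nu_A$ be the spectral measure of $(A^*A)^{1/2}$ in the regular representation, with total mass equal to the number of columns. The von Neumann rank and the Fuglede--Kadison determinant of $A$ are
\[ \rk A=\nu_A((0,\infty)),\qquad \Delta(A)=\exp\int_{(0,\infty)}\log s\,d\nu_A(s). \]
We write $\det'$ for the product of the non-zero singular values, and ``a.a.s.'' for ``with probability tending to $1$''.

In Section \ref{sec:pencils} we break $A$, by finite-dimensional linear algebra, into irreducible \emph{factors}. A factor is \emph{exceptional} if it is equivalent to $w-\zeta$ for a word $w\ne1$ and a root of unity $\zeta$, or if it is self-dual of an ``odd orthogonal'' type (Definition \ref{def:types}). An example of the second kind is $\sum_i(g_i-g_i^{-1})$ for $k\geq 2$, whose new part is skew-symmetric of size $n-1$.

\begin{ther}\label{th:rank}
For every matrix $A$ over $\C\F$, the rank of $A_n^0$ is at most $(n-1)\rk A$. The equality
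\begin{equation}\label{eq:max}
\rank A_n^0=(n-1)\rk A
\end{equation}
holds a.a.s.\ if and only if $A$ has no exceptional factor.
\end{ther}

\begin{ther}\label{th:det}
Let $A$ have algebraic coefficients. Let $\mathcal A_n$ be the whole probability space if $A$ has at most one exceptional factor, and the event \eqref{eq:max} otherwise. Let $\epsilon>0$.
\begin{enumerate}
\item[(a)] There is $C$ such that, for large $n$, with probability at most $\epsilon$ the event $\mathcal A_n$ holds and $A_n$ has a singular value in $(0,n^{-C})$.
\item[(b)] The probability that $\mathcal A_n$ holds and $\left|\frac1n\log\det'A_n-\log\Delta(A)\right|>\epsilon$ tends to $0$.
\end{enumerate}
\end{ther}

In particular, for \emph{every} square $A$ with algebraic coefficients, a.a.s.\ either $\det A_n=0$ or $|\det A_n|^{1/n}=\Delta(A)+o(1)$. One might expect (b) to hold with no restriction at all. It does not.

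\begin{ther}\label{th:counter}
For $k=5$ there are a $5\times5$ matrix $A$ over $\mathbb Z\F$ with $\Delta(A)=2$, and $\delta>0$, such that $\det'A_n\le(2-\delta)^n$ with probability at least $\delta$ for all large $n$.
\end{ther}

Here are two applications.

\begin{cor}\label{cor:regular}
Let $G$ be a connected $d$-regular graph with $d\geq3$, and let $\lambda$ be a real algebraic number. Then a.a.s.\ $\lambda$ is not a new eigenvalue of a random $n$-lift of $G$. Moreover, the average of $\log|\mu-\lambda|$ over the new eigenvalues $\mu$ tends in probability to $\int\log|t-\lambda|\,d\kappa_d(t)$, where $\kappa_d$ is the Kesten--McKay law.
\end{cor}

\begin{cor}\label{cor:torsion}
Let $A$ be a $D\times D$ matrix over $\mathbb Z\F$ with $\rk A=D$ and no exceptional factor. Then a.a.s.\ the torsion subgroup of the cokernel of $A_n$ has order $(\Delta(A)+o(1))^n$.
\end{cor}

The closest earlier results concern regular graphs and digraphs. Their adjacency matrices are a.a.s.\ invertible for fixed $d\ge3$, by Huang \cite{Hu} and M\'esz\'aros \cite{Me}; see also \cite{NW}. Those proofs count kernel vectors over finite fields and give no bound on singular values. He and Huang \cite{HH} recently bounded the small singular values of shifted random regular digraphs and deduced the oriented Kesten--McKay law. For polynomials in Ginibre matrices and almost every shift, see Han \cite{Ha}. A local law for random lifts is proved in \cite{HX}.

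L\"uck's determinant approximation conjecture \cite{Lu} concerns towers of normal subgroups of finite index, and Kammeyer \cite{Ka} has recently given a counterexample to its general form. Theorems \ref{th:det} and \ref{th:counter} address the analogous question for random lifts, which are not normal covers. They say nothing about normal towers. Our exponent $C$ is not effective.

The proof rests on a dichotomy (Lemma \ref{lem:gap}). A non-trivial square factor either is $w-\lambda$ in disguise or has a spectral gap on its ``subsheaves''. In the second case we show that the entries of approximate kernel vectors are algebraically independent (Proposition \ref{prop:generic}). Exchanging two edges then makes the matrix as invertible as its symmetry allows. Since the exchange preserves the distribution of the lift, the matrix had this property to begin with.

Several ingredients are borrowed. Sheaves on graphs and the Euler characteristics of their subsheaves come from Friedman \cite{Fr}. The entropy inequality for random graphs is due to Bowen \cite{Bo} and to Backhausz and Szegedy \cite{BS}, who applied it to eigenvectors; it is also used in \cite{HH}. Part of Lemma \ref{lem:atomic} is a version of the discrete Brascamp--Lieb inequality \cite{CD}; compare also \cite{ST}. Switchings were used for the singularity of regular digraphs by Cook \cite{Co}. Lemma \ref{lem:rate} is the polynomial method of \cite{CG}.

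Section \ref{sec:pencils} classifies the factors. Section \ref{sec:solutions} describes their approximate kernel vectors, and Section \ref{sec:switch} carries out the exchange of edges. Theorems \ref{th:rank} and \ref{th:det} and their corollaries follow in Section \ref{sec:proofs}. Section \ref{sec:counter}, which can be read almost independently, proves Theorem \ref{th:counter}. Some questions are listed in Section \ref{sec:open}.

\section{Pencils and the Factors of a Matrix}\label{sec:pencils}

\subsection{Stable Pencils and their Types}

A \emph{pencil} $P$ consists of finite-dimensional complex spaces $V,E_1,\ldots,E_k$ and linear maps $\alpha_i,\beta_i:V\to E_i$. Put $E=\bigoplus E_i$ and $\chi(P)=\dim V-\dim E$. The matrix of $P$ is $B=(\alpha_i-\beta_ig_i)_i$, so that
\[ (B_nv)(x,i)=\alpha_iv(x)-\beta_iv(xg_i). \]
Thus the unknowns sit on vertices and the equations on edges. The $2k$ vectors $\alpha_iv,\beta_iv$ are the \emph{stubs} of $v\in V$. Together they define a map $\Phi:V\to E\oplus E$.

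We call $P$ a \emph{linearization} of $A$ if, after identity blocks are added, $A$ and $B$ differ by left and right multiplication by invertible matrices over $\C\F$. Every $A$ has one. For each $w$ in a ball containing the support of $A$, introduce an unknown $v_w(x)$ that stands for $v(xw)$. Impose $v_w(x)=v_{w'}(xg_i^{\pm1})$ whenever $w=g_i^{\pm1}w'$ is reduced, and impose $\sum A_wv_w(x)=0$. All of these are edge equations, the last with $\beta=0$. Passing to a linearization preserves the dimension of the kernel. It changes the smallest non-zero singular value, truncated at $1$, by a bounded factor.

A \emph{subpencil} is a choice of subspaces $V',E_i'$ with $\alpha_iV'+\beta_iV'\subseteq E_i'$. The \emph{slope} of $P\ne0$ is $\dim V/(\dim V+\dim E)$, and $P$ is \emph{stable} if all its proper non-zero subpencils have smaller slope. As usual, a non-zero morphism between stable pencils of equal slope is an isomorphism, and their endomorphisms are scalars.

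Take a smallest subpencil of maximal slope, pass to the quotient, and repeat. This gives a filtration whose quotients are stable and have non-increasing slopes. These quotients, for a linearization of $A$, are the \emph{factors} of $A$. Our theorems hold for any choice of linearization and filtration. For algebraic $A$ we choose both over $\overline{\mathbb Q}$. Stability is unaffected, because the subpencils of given dimensions form a variety defined over $\overline{\mathbb Q}$.

When $\Phi$ is injective, the \emph{dual} pencil $P^\vee$ has edge spaces $E_i^*$ and vertex space
\[ V^\vee=\Big\{(p_i,q_i)_i\in E^*\oplus E^*:\ \sum_i\alpha_i^Tp_i-\beta_i^Tq_i=0\Big\}, \]
with stubs $p_i,q_i$. We have $\chi(P^\vee)=-\chi(P)$ and $P^{\vee\vee}=P$. A left null vector $u$ of $B_n$ is the same as a null vector of $B_n^\vee$ with stubs $u(x,i)$, $u(xg_i^{-1},i)$. By orthogonal projection to $V^\vee$, approximate null vectors correspond as well, up to constant factors and with mean zero preserved. Summing the defining relation of $V^\vee$ over the vertices gives Green's identity: for all $u,v$,
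\begin{equation}\label{eq:green}
\sum_{(x,i)}\big\langle (B_n^\vee u)(x,i),\alpha_iv(x)\big\rangle+\big\langle\beta_i^\vee u(xg_i),(B_nv)(x,i)\big\rangle=0 .
\end{equation}

\begin{lem}\label{lem:basic}
Let $P$ be stable with $V,E\ne0$.
\begin{enumerate}
\item[(a)] $\Phi$ is injective and $P^\vee$ is stable.
\item[(b)] If $\chi(P)<0$, or if $\chi(P)=0$ and $\dim V\geq2$, then every non-zero $v\in V$ has at least two non-zero stubs.
\item[(c)] If $\chi(P)=0$ and $\dim V\ge2$, then all $\alpha_i,\beta_i$ are onto.
\end{enumerate}
\end{lem}

\begin{proof}
A non-zero vector in $\ker\Phi$ spans a subpencil of slope $1$. Let $d=\dim V$ and $e=\dim E$. For $E'=\bigoplus E_i'$ of dimension $0<e'<e$, let $d'=\dim\Phi^{-1}(E'\oplus E')$. Stability says that $d'/e'<d/e$ for all such $E'$. The largest subpencil of $P^\vee$ with edge space $E'^\perp$ has vertex dimension $2(e-e')-(d-d')$. The corresponding inequality for it is equivalent to $d'/e'<d/e$. This proves (a).

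A vector violating (b) generates a proper subpencil with $\chi\ge0$. For (c), suppose $\alpha_iV$ lies in a hyperplane $E_i'$. Then $\beta_i^{-1}E_i'$, together with $E_i'$ and the other $E_j$, is a proper non-zero subpencil with $\chi\geq0$. The case of $\beta_i$ is symmetric.
\end{proof}

Let $w\ne1$ be cyclically reduced and $\lambda\neq0$. Draw a cycle that reads $w$. Give $V$ one coordinate for each vertex, and $E_i$ one for each $i$-edge. Let $\alpha_i$ and $\beta_i$ read the coordinates at the tail and the head of each $i$-edge. After one entry is multiplied by $\lambda^{\pm1}$, this is a linearization $C(w,\lambda)$ of $w-\lambda$. Duals and complex conjugates of such pencils have the same form.

\begin{defi}\label{def:types}
Let $P$ be stable with $\chi(P)=0$. It is a \emph{unit} if $\dim V=1$ and $B$ is a scalar multiple of $1$ or of a generator. It is \emph{cyclic} if it is isomorphic to some $C(w,\lambda)$. Otherwise $\dim V\geq 2$, and we call $P$ \emph{expanding}.

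An isomorphism $P\to P^\vee$ is a family of non-degenerate bilinear forms $J_i$ on $E_i$ with
\[ \sum_iJ_i(\alpha_iv,\alpha_iv')-J_i(\beta_iv,\beta_iv')=0\qquad(v,v'\in V). \]
It is unique up to a scalar, so the $J_i$ are all symmetric or all skew. We call $P$ \emph{orthogonal} or \emph{symplectic} accordingly. An orthogonal $P$ is \emph{odd} if $\dim\ker B(1)$ or some $\dim E_i$ is odd.

A factor is \emph{exceptional} if it is cyclic with $\lambda$ a root of unity, or expanding and odd orthogonal.
\end{defi}

Duals and conjugates of expanding pencils are expanding. Call a sequence of random matrices \emph{well conditioned} if for every $\epsilon>0$ there is $C$ such that, for large $n$, the probability of a singular value in $(0,n^{-C})$ is at most $\epsilon$. Most of the paper is devoted to the following statement.

\begin{prop}\label{prop:factor}
Let $P$ be stable.
\begin{enumerate}
\item[(a)] If $\chi(P)<0$ then $B_n^0$ is a.a.s.\ injective. If $\chi(P)>0$ it is a.a.s.\ surjective.
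\item[(b)] If $P$ is expanding and not orthogonal, then $B_n^0$ is a.a.s.\ invertible.
\item[(c)] If $P$ is expanding and orthogonal, then a.a.s.\ $\dim\ker B_n^0\le1$, and always
\[ \dim\ker B_n^0\equiv(n-1)\dim\ker B(1)+\sum_{i:\ \sigma_i\ \mathrm{odd}}\dim E_i\pmod2 . \]
\end{enumerate}
In all these cases $B_n^0$ is well conditioned.
\end{prop}

\subsection{A Spectral Gap for Subsheaves}

Let $P$ be stable with $V,E\neq0$, and put $\theta=\dim E/\dim V$. By King's theorem \cite[\S6]{Ki} there are inner products on $V$ and the $E_i$ such that
\begin{equation}\label{eq:king}
\sum_i(\alpha_i^*\alpha_i+\beta_i^*\beta_i)=\theta I_V,\qquad\alpha_i\alpha_i^*+\beta_i\beta_i^*=I_{E_i}.
\end{equation}
We fix them. They satisfy \eqref{eq:king} also on orthogonal direct sums of stable pencils with the same $\theta$.

On a set with a right $\F$-action, a \emph{field} $Z$ assigns to each point $x$ operators $Z_0(x)$ on $V$ and $Z_i(x)$ on $E_i$. Its \emph{energy} is $\En(Z)=\En_1(Z)+\En_1(Z^*)$, where, in Hilbert--Schmidt norms,
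\[ \En_1(Z)=\sum_{x,i}\|Z_i(x)\alpha_i-\alpha_iZ_0(x)\|^2+\|Z_i(x)\beta_i-\beta_iZ_0(xg_i)\|^2 . \]
A \emph{subsheaf} $W$ consists of subspaces $W_0(x)\subseteq V$ and $W_i(x)\subseteq E_i$ with $\alpha_iW_0(x)+\beta_iW_0(xg_i)\subseteq W_i(x)$. Put
\[ \chi(W)=\sum_x\Big(\dim W_0(x)-\sum_i\dim W_i(x)\Big), \]
and let $\Pi$ be the field of orthogonal projections onto $W$. Since $\Pi_i\alpha_i\Pi_0=\alpha_i\Pi_0$, we have
\[ \|\Pi_i\alpha_i-\alpha_i\Pi_0\|^2=\tr(\Pi_i\alpha_i\alpha_i^*)-\tr(\Pi_0\alpha_i^*\alpha_i), \]
and likewise for $\beta_i$. On a finite set, \eqref{eq:king} therefore gives
\begin{equation}\label{eq:chi}
-\chi(W)=\tfrac12\En(\Pi)+(\theta-1)\sum_x\dim W_0(x).
\end{equation}
The same holds, with integrals, for a measure-preserving action on a probability space. When $\theta=1$ it also holds for a subsheaf that is everything outside a finite set.

\begin{lem}\label{lem:gap}
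For every orthogonal direct sum of expanding pencils there is $\gamma>0$ such that $\En(Z)\geq\gamma\|Z\|^2$ for all square-summable fields on $\F$.
\end{lem}

\begin{proof}
The energy is the quadratic form of a positive matrix $\Lambda$ over $\C\F$. Suppose that $\Lambda$ is not invertible in the regular representation. Then it annihilates a non-zero vector $\zeta$ in some unitary representation $(\pi,\mathcal H)$ weakly contained in the regular one. For $h\in\mathcal H$, the field $Z^h(g)=\langle\pi(g)\zeta,h\rangle$ is bounded and has zero energy.

The bounded fields of zero energy form a von Neumann algebra $\mathcal C$. The evaluations at points are normal homomorphisms to finite-dimensional algebras, and they separate the elements of $\mathcal C$. So $\mathcal C$ is a product of matrix algebras. The group $\F$ acts on $\mathcal C$ by left translation, and $h\mapsto Z^h$ is equivariant and non-zero. Choose a factor of $\mathcal C$ to which this map projects non-trivially, and let $H$ be its stabilizer. Then $\pi|_H$ has a finite-dimensional subrepresentation. As $\pi|_H$ is weakly contained in the regular representation of $H$, the group $H$ is amenable. Hence it is trivial or cyclic.

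Multiply the unit of this factor by the projection onto one of the expanding summands $P'$, chosen so that the product $p$ is non-zero. The translates of $p$ by $\F/H$ are mutually orthogonal. Their sum is a constant projection of zero energy, so it defines a direct summand of $P'$. By stability this summand is $P'$.

Consequently the vertex and edge spaces of $P'$ are direct sums of pieces indexed by the vertices and edges of $H\backslash T$, where $T$ is the Cayley tree. The maps $\alpha_i,\beta_i$ send vertex pieces to incident edge pieces. By Lemma \ref{lem:basic}(b),(c), these maps are onto, and the non-zero pieces form a finite subgraph of minimum degree at least $2$. Since $H\backslash T$ has at most one cycle, the subgraph is that cycle. Now $\chi(P')=0$ forces all the maps along the cycle to be isomorphisms. An eigenline of their composition generates a subpencil $C(w,\lambda)$. By stability it equals $P'$, a contradiction.
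\end{proof}

\section{Solutions on a Typical Lift}\label{sec:solutions}

\subsection{Typical Lifts}

Write $H(\cdot)$ for Shannon entropy. Functions on $[n]$ are regarded as random variables at a uniform point.

\begin{lem}\label{lem:typical}
\begin{enumerate}
\item[(R1)] For every orthogonal direct sum of expanding pencils there is $\gamma>0$ such that a.a.s.\ $\En(Z)\geq\gamma\|Z-\overline Z\|^2$ for all fields on $[n]$. Here $\overline Z$ is the mean of $Z$.
\item[(R2)] For every $\epsilon>0$ there is $\delta>0$ such that a.a.s.\ every set of $s\le\delta n$ vertices spans at most $(1+\epsilon)s$ edges.
\item[(R3)] For every $m$, a.a.s.\ all labellings $\eta_1,\ldots,\eta_k:[n]\to[m]$ satisfy $H(\xi)\geq\sum_iH(\eta_i)-n^{-1/2}$, where $\xi(x)=(\eta_i(x),\eta_i(xg_i^{-1}))_i$.
\item[(R4)] Every $w\ne1$ has a.a.s.\ at most $\sqrt n$ fixed points.
\end{enumerate}
\end{lem}

\begin{proof}
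The theorem of Bordenave and Collins \cite{BC} (see also \cite{CG}) states that $\|A_n^0\|$ tends in probability to the norm of $A$ in the regular representation, for every matrix $A$ over $\C\F$. Applied to $\|\Lambda\|-\Lambda$ and combined with Lemma \ref{lem:gap}, it gives (R1).

The probability that (R2) fails is at most $\sum_{s\le\delta n}\binom ns2^{ks}(s/n)^{(1+\epsilon)s}$. This is $o(1)$ for small $\delta$.

For (R3), there are $n^{O(1)}$ possible empirical distributions of $\xi$, each shared by at most $e^{nH(\xi)}$ functions. A given function is compatible with $\sigma_1,\ldots,\sigma_k$ with probability at most $n^{O(1)}e^{-n\sum H(\eta_i)}$. Take a union bound.

Finally, the expected number of fixed points of $w$ is bounded \cite{Ni,LP}.
\end{proof}

To treat ``smaller than every power of $n$'' as zero, we pass to an ultraproduct along an arbitrary sequence $n\to\infty$. We stay there until the end of Section \ref{sec:switch}. Probabilities are Loeb measures, and we use countable saturation and Keisler's Fubini theorem; see \cite{AF}. Let $(\Omega,\mu)$ be the Loeb space of $[n]$. Almost every $\sigma=(\sigma_1,\ldots,\sigma_k)$ satisfies the countably many instances of Lemma \ref{lem:typical} that we need. In this section we fix such a $\sigma$. Then (R1) holds for bounded measurable fields on $\Omega$, and (R3) holds for measurable labellings with no error term.

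An internal number or vector is \emph{moderate} if its norm is at most $n^C$ for some standard $C$. It is \emph{negligible} if its norm is at most $n^{-C}$ for every standard $C$. It makes no difference which $\ell^p$ norm is used. The moderate numbers modulo the negligible ones form Robinson's field $K=K_0(\sqrt{-1})\supset\C$, where $K_0$ is real closed. Bounded elements of $K$ have standard parts in $\C$.

A function $\Omega\to K$ is \emph{measurable} if it is almost everywhere the reduction of an internal function. By saturation, this class is closed under operations that are rational on each part of a countable measurable partition. A \emph{solution} of $P$ is a measurable $X:\Omega\to V\otimes K$ with $\alpha_iX(x)=\beta_iX(xg_i)$ almost everywhere. Constancy of solutions is also meant almost everywhere.

Call $P$ \emph{rigid} if it is expanding, or if it is stable with $\chi(P)<0$ and $V\ne0$.

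\subsection{Solutions are not Localized}

\begin{lem}\label{lem:peel}
Let $P$ be rigid. There are standard $\delta>0$ and $M$, and a finite list of complex matrices, with the following property. Declare any $m$ edges to be \emph{cut}. Every internal set $S$ with $|S|\le\delta n$ has an internal subset $S'$ with $|S'|\le\max(|S|/2,Mm)$ such that for $x\in S\setminus S'$ and every $v$, the value $v(x)$ is a sum of at most $M$ terms. Each term is a matrix from the list applied either to a value of $v$ outside $S$ or to a value of $B_nv$ on an uncut edge, within distance $M$ of $x$.
\end{lem}

\begin{proof}
Let $W$ be a subsheaf for which $W_0$ is supported on $s\le n/2$ vertices. Then
\begin{equation}\label{eq:small}
-\chi(W)\geq\gamma' s
\end{equation}
for a standard $\gamma'>0$. If $\chi(P)<0$ this is immediate from \eqref{eq:chi}. If $P$ is expanding, use also (R1) and the bound $\|\Pi_0-\overline{\Pi}_0\|^2\geq(1-s/n)\|\Pi_0\|^2$.

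Put $W^0(x)=V$ on $S$ and $W^0(x)=0$ elsewhere. Let $W^{t+1}(x)$ consist of those vectors in $W^t(x)$ whose stub on each uncut edge lies in the image of $W^t$ from the other end. Suppose that $W^t$ is supported on $s>0$ vertices, and that its dimension drops at $b$ vertices in this round. Make $W^t$ a subsheaf by giving each edge the sum of the two images.

The two images differ on at most $2kb+m$ edges. Every other edge with a non-zero space has both ends in the support, and its dimension is at most that of either end. Apply (R2) to each component of the support. A spanning tree and one more edge can be assigned injectively to endpoints, so all but $\epsilon s$ of the edges spanned by the support can be so assigned. Hence
\[ \gamma's\le-\chi(W^t)\le(\epsilon s+2kb+m)\dim E . \]
Take $\epsilon=\gamma'/(4\dim E)$. As long as $s\geq m/\epsilon$, we get $b\geq\epsilon s/k$, so the total dimension drops by a constant factor. After a bounded number $R$ of rounds, the support $S'$ of $W^R$ has the required size.

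Now map the ball of radius $R$ in the Cayley tree to the lift by $g\mapsto xg$. Consider a function on the ball that vanishes over the complement of $S$ and satisfies the equations over uncut edges. By induction its value at $g$ lies in $W^{R-|g|}(xg)$. For $x\notin S'$ it therefore vanishes at the centre. So for an arbitrary function on the ball, the central value is a linear function of the values over the complement of $S$ and of the errors over uncut edges. There are only finitely many patterns on the ball, which gives the finite list.
\end{proof}

Call finitely many edges \emph{scattered} if their neighbourhoods of every standard radius are disjoint trees. By (R4), independent uniform edges are almost surely scattered.

\begin{lem}\label{lem:deloc}
Let $P$ be rigid. Let $v$ be a moderate vector of mean zero such that $B_nv$ is negligible outside finitely many scattered edges. If the solution defined by $v$ is constant, then $v$ is negligible.
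\end{lem}

\begin{proof}
The constant lies in the kernel of $B(1)$ over $K$. Subtract it, and cut the $m$ exceptional edges. For standard $N$, the set where $|v|>n^{-N}$ has measure zero. Apply Lemma \ref{lem:peel} $O(\log n)$ times. Each application loses a constant factor, so $|v|\le n^{C-N}$ outside $Mm$ vertices, with $C$ independent of $N$. Thus the reduction of $v$ over $K$ has finite support, and the support is empty if $m=0$.

Consider the graph spanned by this support and the uncut edges. A component containing an end of a cut edge is a tree and contains just one such end. It therefore has a vertex at which at most one stub is non-zero. This contradicts Lemma \ref{lem:basic}(b), which is a rank condition and so holds over $K$. Hence $B_nv$ is negligible on the cut edges too, and the case $m=0$ applies.

So the original vector is a constant plus a negligible vector. Its mean is zero, so the constant is negligible.
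\end{proof}

\subsection{Solutions with Countably Many Values}

\begin{lem}\label{lem:atomic}
A solution $X$ of a rigid pencil that takes countably many values is constant.
\end{lem}

\begin{proof}
\emph{The entropy is finite.} Choose a set $S_0$ of measure less than $\delta$ outside which $X$ takes finitely many values. Lemma \ref{lem:peel}, with $m=0$, gives sets $S_0\supseteq S_1\supseteq\cdots$ with $\mu(S_j)\le2^{-j}$. Outside $S_j$, the coordinates of $X$ are polynomials of degree at most $j+1$ in finitely many fixed elements of $K$, with integer coefficients of size at most $C^{j+1}$. So $X$ takes at most $\exp(C'(j+1)^{C'})$ values there. It follows that $H(X)<\infty$.

\emph{Entropy is proportional to dimension.} For a subspace $Q\subseteq V^*$, let $h(Q)$ be the entropy of $(q(X))_{q\in Q}$. This function is monotone and submodular. For $R\subseteq E_i^*$, put $h_i(R)=h(\alpha_i^TR)=h(\beta_i^TR)$. Applying (R3) to finite truncations of the labels $\alpha_iX$ gives
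\begin{equation}\label{eq:ent}
h(V^*)\geq\sum_ih_i(E_i^*).
\end{equation}

For $t>0$ the infimum of $h(Q)-t\dim Q$ is attained. Indeed, take the largest dimension in which it is approached. Two near-minimizers of that dimension coincide, because their sum is a near-minimizer. Let $Q_t$ be the largest minimizer, and define $R_{i,t}$ in the same way from $h_i$. The minimum is concave in $t$ with right derivative $-\dim Q_t$. Therefore
\[ h(V^*)=\int_0^\infty(\dim V-\dim Q_t)\,dt, \]
and similarly for $h_i(E_i^*)$.

Put $R=R_{i,t}$ and $R'=R\cap(\alpha_i^T)^{-1}Q_t$. Then
\[ h(Q_t+\alpha_i^TR)-h(Q_t)\le h_i(R)-h_i(R')\le t\dim(R/R'). \]
So $Q_t+\alpha_i^TR$ is a minimizer, and $\alpha_i^TR\subseteq Q_t$. The same holds for $\beta_i$. The annihilators of $Q_t$ and the $R_{i,t}$ thus form a subpencil $P_t$, and \eqref{eq:ent} reads $\int_0^\infty\chi(P_t)\,dt\geq0$.

If $\chi(P)<0$, this forces $P_t=0$ for almost all $t$, so $H(X)=0$. If $P$ is expanding, it forces $P_t\in\{0,P\}$ for almost all $t$. There is then $c\geq0$ such that $h(Q)\geq c\dim Q$ for all $Q$, with equality for $V^*$, $\alpha_i^TE_i^*$ and $\beta_i^TE_i^*$. By submodularity, the subspaces for which equality holds form a lattice $\mathcal T$ under sum and intersection. We must show that $c=0$.

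\emph{Suppose that $\mathcal T$ is not distributive.} Being modular, it contains distinct $Q_1,Q_2,Q_3$ with the same pairwise intersection $Q_0$ and the same pairwise sum. Choose a basis of $Q_3$ modulo $Q_0$, and write each basis vector as a sum of vectors from $Q_1$ and $Q_2$. Evaluating on $X$ gives random vectors $Y_1$, $Y_2$ and $Y_3=Y_1+Y_2$.

Condition on the values of $Q_0$. With $s=\dim(Q_1/Q_0)$, each $Y_j$ has conditional entropy $cs$, and each pair has conditional entropy $2cs$. So $Y_2$ is conditionally independent of $Y_1$, and also of $Y_1+Y_2$. The conditional law of $Y_1$ is then invariant under translation by the difference of any two atoms of $Y_2$. An atomic probability measure on a torsion-free group has no non-zero period. Hence $Y_2$ is conditionally deterministic, and $c=0$.

\emph{Suppose that $\mathcal T$ is distributive.} Then it is finite. For a join-irreducible $U\in\mathcal T$, let $d_U$ be the codimension in $U$ of the largest member of $\mathcal T$ strictly below it. Then $\dim Q=\sum_{U\subseteq Q}d_U$ for every $Q\in\mathcal T$.

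The map $\beta_i^T(\alpha_i^T)^{-1}$ is an isomorphism from the part of $\mathcal T$ below $\alpha_i^TE_i^*$ to the part below $\beta_i^TE_i^*$. Draw an $i$-edge from each join-irreducible in its domain to the image. The weight $d_U$ is constant on components of this graph. The vertices have total weight $\dim V$, and the edges have total weight $\dim E=\dim V$. So some component contains a cycle.

Unroll this cycle to a path with $\ell$ vertices in the Cayley tree. The vertices carry subspaces of $V^*$ of one dimension $s>0$, and the edges carry the corresponding subspaces of the $E_i^*$. Their annihilators, together with the full spaces off the path, form a subsheaf with $\chi=-s$. By \eqref{eq:chi} we have $\En(1-\Pi)=2s$, whereas $\|1-\Pi\|^2\geq\ell s$. For large $\ell$ this contradicts Lemma \ref{lem:gap}.
\end{proof}

\subsection{Algebraic Independence}

\begin{prop}\label{prop:generic}
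\begin{enumerate}
\item[(a)] Every solution of a stable pencil with $\chi<0$ is constant.
\item[(b)] Let $P_1,\ldots,P_m$ be pairwise non-isomorphic expanding pencils. For each $j$, let $X_{j,1},\ldots,X_{j,r_j}$ be solutions of $P_j$ that are linearly independent over $K$ modulo constants. Let $L\subset K$ be a countable field. Then for almost every $x$, the coordinates of all the $X_{j,l}(x)$ are algebraically independent over $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Combine the given solutions and their complex conjugates into one solution $X$ of a direct sum $P$ of stable pencils. Enlarge $L$ so that it is closed under conjugation and contains $\sqrt{-1}$ and the entries of $P$. Let $t(x)$ and $t_i(x)$ be the transcendence degrees over $L$ of $X(x)$ and $\alpha_iX(x)$. They equal the transcendence degrees of the real and imaginary parts over $L_0=L\cap K_0$.

Choose $L$ to minimize $\int(t+\sum t_i)\,d\mu$ among such countable fields. The minimum is attained by a countable compositum. Enlarging $L$ further then changes $t$ and $t_i$ only on a null set.

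\medskip\noindent\emph{Step 1: $\int t\,d\mu\geq\sum_i\int t_i\,d\mu$.} Partition $\Omega$ according to the first transcendence basis among the real coordinates of $\alpha_iX(x)$. On a part where this basis has size $a\geq1$, it defines a map to $K_0^a$. By the choice of $L$, this map gives measure zero to every hypersurface over $K_0$.

We use polynomial partitioning \cite{GK}. The polynomial ham sandwich theorem says that any $N$ finite multisets in $\mathbb R^a$ can be bisected by a non-zero polynomial of degree $O(N^{1/a})$, in the sense that each open side contains at most half of each multiset. Apply it repeatedly to internal lifts, and scale each polynomial to have largest coefficient $1$. For a standard integer $D$, we get $s=a\log_2D-O(1)$ non-zero polynomials over $K_0$, of degree at most $D$, whose sign vector is uniform on $\{\pm\}^s$.

Let $\eta_i(x)$ record the transcendence basis and the sign vector. Then
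\[ H(\eta_i)\geq\log D\int t_i\,d\mu-O(1). \]
Since $\alpha_iX(xg_i^{-1})=\beta_iX(x)$, the label $\xi(x)$ of (R3) is a function of $X(x)$. The ideal of relations over $L_0$ among the real coordinates of $X(x)$ takes countably many values. Where it is fixed, all the transcendence bases are fixed. There $\xi(x)$ is determined by the signs of $O(\log D)$ polynomials of degree at most $D$ at a point of a fixed variety of dimension at most $b=t(x)$.

By Barone and Basu \cite{BB}, over any real closed field, $s$ polynomials of degree at most $D$ realize $O((sD)^b)$ sign conditions on a fixed variety of dimension at most $b$. Use this for finitely many ideals that cover all but an arbitrarily small measure. On the rest, use it for the ambient space. We get
\[ \limsup_{D\to\infty}\frac{H(\xi)}{\log D}\le\int t\,d\mu , \]
and (R3) completes the step.

\medskip\noindent\emph{Step 2: the tangent subsheaf.} Let $\partial$ range over the derivations of $K$ over $L$, and put
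\[ T_0(x)=\{\partial X(x)\},\qquad T_i(x)=\{\partial\alpha_iX(x)\}. \]
These are $K$-subspaces of dimensions $t(x)$ and $t_i(x)$. They are measurable, being kernels of Jacobians of the ideals of relations. They form a subsheaf $T$ over $K$, and $\chi(T)\geq0$ by Step 1.

The orthogonal projections onto any measurable subsheaf over $K$ are bounded. Their standard parts define a complex subsheaf with the same dimensions. In case (a), \eqref{eq:chi} now gives $T_0=0$. So $X$ is algebraic over $L$, and Lemma \ref{lem:atomic}, applied to each summand, shows that it is constant. In case (b), \eqref{eq:chi} and (R1) give:
\begin{quote}
$(*)$ The standard part of a measurable subsheaf over $K$ with $\chi\ge0$ is constant, and is an orthogonal direct summand of $P$.
\end{quote}

\noindent\emph{Step 3: $T$ itself is constant.} By $(*)$ we have $P=P'\oplus P''$, where $T(x)$ is the graph of an infinitesimal map $\psi(x)$ from $P'$ to $P''$. The field $\psi$ intertwines the $\alpha_i$ and $\beta_i$ along edges.

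For $\kappa\in K$ and $\psi'\in\Hom(P',P'')\otimes K$, the graph of $\kappa(\psi-\psi')$ is again a subsheaf with $\chi=0$. Apply $(*)$ to it. If $\kappa(\psi-\psi')$ is bounded on a set of positive measure, then almost everywhere it is infinitesimally close to one fixed element of $\Hom(P',P'')$.

Lift $\psi$ to an internal function. Let $\varrho$ be the least radius of a ball, centred at an internal element $\psi'$ of $\Hom(P',P'')$, that contains at least half of its values. If $\varrho$ were not negligible, the preceding paragraph with $\kappa=1/\varrho$ would give a smaller such ball. So $\psi=\psi'$ over $K$ on a set of measure at least $1/2$. Taking $\kappa=n^N$ for every standard $N$ shows that $\psi=\psi'$ almost everywhere.

\medskip\noindent\emph{Step 4: conclusion.} By Step 3, $T$ is the image of an idempotent endomorphism $q$ of $P\otimes K$. Adjoin the entries of $q$ to $L$. This changes $T$ only on a null set. Now every derivation kills $(1-q)X$, so this solution is algebraic over $L$. By Lemma \ref{lem:atomic} it is constant, and we adjoin this constant to $L$ as well. Thus $X(x)$ lies in a fixed translate of $T_0$ and has transcendence degree $\dim T_0$. It is a generic point of that affine space.

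By Schur's lemma, $q$ acts on each isotypic part of $P$ through a matrix on the multiplicity space. So the projection of $T_0$ to the original, unconjugated coordinates is $\bigoplus_jV_j\otimes U_j$ for some subspaces $U_j\subseteq K^{r_j}$. If $U_j$ were proper, a non-trivial combination of the $X_{j,l}$ would be constant. Hence the projection is onto, which proves (b).
\end{proof}

\section{The Smallest Singular Value of a Factor}\label{sec:switch}

We now prove Proposition \ref{prop:factor}. Suppose that $B_n^0$ is not well conditioned. Then for some $\epsilon>0$ there are $n_j\to\infty$ for which a singular value lies in $(0,n_j^{-j})$ with probability at least $\epsilon$. In the ultraproduct along this sequence, a non-zero negligible singular value has positive probability. The a.a.s.\ statements transfer in the same way, so it is enough to work in an arbitrary ultraproduct.

Part (a) is quick. Let $\chi(P)<0$. A unit vector of mean zero with negligible image is impossible, by Proposition \ref{prop:generic}(a) and Lemma \ref{lem:deloc}. For $\chi(P)>0$ apply this to $P^\vee$. The cases $V=0$ and $E=0$ are trivial.

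From now on $P$ is expanding. All vectors have mean zero, and we write $B$ for $B_n^0$. Linear algebra ``over $K$'' refers to moderate vectors modulo negligible ones. Let $c$ be the number of negligible singular values of $B$. By the singular value decomposition, the kernel $\mathcal N$ and the left kernel $\mathcal N^\vee$ of $B$ over $K$ both have dimension $c$, and the image of $B$ is the annihilator of $\mathcal N^\vee$.

Consider vectors that are linearly independent over $K$ and satisfy the equations outside finitely many scattered edges. By Lemma \ref{lem:deloc} they are linearly independent modulo constants as solutions. So Proposition \ref{prop:generic}(b) applies to them, and we use this without further comment.

We may assume that $e=\dim E_1>0$. Identify a vertex $x$ with the edge $(x,1)$, and write $\alpha,\beta,g$ for $\alpha_1,\beta_1,g_1$. Exchanging the heads of the edges $x$ and $y$ produces a lift $\sigma'$ with matrix
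\[ B'=B+(\delta_x-\delta_y)\otimes\tau,\qquad\tau v=\beta v(xg)-\beta v(yg). \]
For independent uniform $x,y$, the triple $(\sigma',x,y)$ has the same law as $(\sigma,x,y)$. Let $x_1,x_2$ be two more independent uniform edges, and put $N=(\delta_{x_1}-\delta_{x_2})\otimes E_1$.

\subsection{One Source Makes the Matrix Surjective}

\begin{lem}\label{lem:onto}
Almost surely the map $(v,s)\mapsto Bv+s$, with $s\in N$, has a moderate right inverse. In particular $c\le e$.
\end{lem}

\begin{proof}
Let $u$ be a unit vector minimizing $\|B^Tu\|^2+|u(x_1)-u(x_2)|^2$, chosen as an internal function of $(\sigma,x_1,x_2)$. Let $\mathcal B$ be the event that this minimum is negligible. We must show that $\mathcal B$ is null.

On $\mathcal B$, the vector $u$ gives a non-constant solution of $P^\vee$. By Proposition \ref{prop:generic}(b) and Lemma \ref{lem:basic}(c), $u(x)-u(y)$ is almost surely not negligible.

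On the other hand, $B$ is square, so there are orthonormal $v^1,\ldots,v^e$ with $Bv^l\in N$. Choose them as functions of $(\sigma,x_1,x_2)$. By the same proposition, $\tau v^1,\ldots,\tau v^e$ almost surely span $E_1\otimes K$. Let $u'$ be the vector chosen for $\sigma'$, and suppose that $\mathcal B$ holds for $\sigma'$. Pairing $u'$ with
\[ B'v^l\in N+(\delta_x-\delta_y)\otimes\tau v^l \]
shows that $u'(x)-u'(y)$ \emph{is} negligible. Since $(\sigma,x,y,x_1,x_2)$ and $(\sigma',x,y,x_1,x_2)$ have the same law, $\mathcal B$ is null.
\end{proof}

\subsection{Exchanging Two Edges}

By Lemma \ref{lem:onto}, the space $W=\{v:Bv\in N\}$ has dimension $e$ over $K$, and it contains $\mathcal N$. For each edge $y$ there is also a moderate linear map $C_y$ on $E_1$, chosen internally from $(\sigma,x_1,x_2,y)$, with
\[ BC_yj\in(\delta_y-\delta_{x_1})\otimes j+N . \]
Define $W^\vee$ and $C_y^\vee$ in the same way for $P^\vee$. If $P\cong P^\vee$, take them to be the images of $W$ and $C_y$ under the isomorphism $J$. Define the $e\times e$ matrices
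\[ G_{xy}=\beta\,C_y(xg),\qquad G^\vee_{xy}=\beta^\vee C^\vee_y(xg). \]

By the \emph{data of $x$} we mean the values of $C_x$, of $C_x^\vee$, and of fixed bases of $W$ and $W^\vee$, at the endpoints of the edges $x,x_1,x_2$. These are at most $M$ elements of $K$, for a constant $M$. Let $L_{xy}$ be the field generated by the data of $x$, the data of $y$, and the entries of $P$, $P^\vee$ and $J$.

Let $c'$ be the number of negligible singular values of $B'$. By Proposition \ref{prop:generic}(b) and the bound $c\le e$, almost surely $\tau$ is injective on $\mathcal N$, and
\[ E_0=\{j\in E_1\otimes K:\ \langle u(x)-u(y),j\rangle=0\text{ for all }u\in\mathcal N^\vee\} \]
has dimension $e-c$.

A vector $v$ lies in $\ker B'$ if and only if $Bv=-(\delta_x-\delta_y)\otimes j$ with $j=\tau v$. The first equation is solvable exactly when $j\in E_0$. Its solutions are then
\[ v=v_0+w(j)-(C_x-C_y)j,\qquad v_0\in\mathcal N, \]
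where $w(j)\in W$ cancels the errors at $x_1$ and $x_2$. We can take $w(j)$ linear in $j$, with coordinates defined over $L_{xy}$. Imposing $j=\tau v$, we find that $c'$ is the nullity of the square matrix
\[ \Xi=Z-G_{xy}-G_{yx}:\ E_0\longrightarrow(E_1\otimes K)/\tau\mathcal N . \]
Here $Z$, $E_0$ and $\tau\mathcal N$ are all defined over $L_{xy}$.

Now apply \eqref{eq:green} to $u=C_y^\vee j^\vee$ and $v=C_xj$. Only the edges $x,y,x_1,x_2$ contribute, and $G_{yx}=\alpha C_x(y)$. Hence
\begin{equation}\label{eq:recip}
G_{yx}=-(G^\vee_{xy})^T+Z',\qquad Z'\text{ defined over }L_{xy}.
\end{equation}

Call the pair $(x,y)$ \emph{generic} if the entries of $G_{xy}$ are algebraically independent over $L_{xy}$. When $P\not\cong P^\vee$, require this of the entries of $G_{xy}$ and $G^\vee_{xy}$ together. Suppose that $(x,y)$ is generic.
\begin{itemize}
\item If $P\not\cong P^\vee$, then $\Xi$ is a generic matrix by \eqref{eq:recip}. So $c'=0$.
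\item Let $P\cong P^\vee$, with $J_1^T=\varepsilon J_1$. Then $E_0$ is the $J_1$-orthogonal complement of $\tau\mathcal N$. So $c'$ is the nullity of the form $J_1(j',\Xi j)$ on $E_0$. The form $b(j',j)=J_1(j',G_{xy}j)$ is generic on $E_0$. By \eqref{eq:recip},
\[ J_1(j',\Xi j)=Z''(j',j)-\big(b(j',j)-\varepsilon\,b(j,j')\big), \]
with $Z''$ defined over $L_{xy}$. The top-degree terms of the minors show that its rank is at least that of $b-\varepsilon b^T$. This is a generic symmetric form when $P$ is symplectic, and a generic skew form when $P$ is orthogonal. So $c'=0$ in the first case and $c'\le1$ in the second.
\end{itemize}

It remains to see that this bound on $c'$ holds almost surely. The difficulty is that the data of $x$ might depend algebraically on $G_{xy}$. Take independent uniform edges $y_1,\ldots,y_m$. The columns of all the $C_{y_l}$ are linearly independent over $K$, as their errors at the $y_l$ show. The same holds for the $C^\vee_{y_l}$.

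Apply Proposition \ref{prop:generic}(b). For almost every $x$, the entries of all the $G_{xy_l}$ are algebraically independent over the field generated by the data of the $y_l$ and the fixed constants. The entries of the $G^\vee_{xy_l}$ may be included when $P\not\cong P^\vee$. Adjoining the data of $x$ lowers the total transcendence degree by at most $M$. So $(x,y_l)$ is generic for all but at most $M$ indices $l$. By symmetry among the $y_l$, the bound on $c'$ fails with probability at most $M/m$, and $m$ is arbitrary.

Finally, $c$ and $c'$ have the same law. So almost surely $c=0$ if $P$ is not orthogonal, which proves part (b), and $c\le1$ if $P$ is orthogonal.

\subsection{Parity}

Let $P$ be orthogonal. The forms $J_i\oplus(-J_i)$ define a non-degenerate symmetric form $\mathbf J$ on the functions $[n]\to E\oplus E$ of mean zero. Let $\mathbf V$ consist of the functions with values in $\Phi V$. Let $\mathbf D_\sigma$ consist of those whose two stubs agree on every edge. Both subspaces are maximal isotropic, and $\ker B\cong\mathbf V\cap\mathbf D_\sigma$ exactly.

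The subspace $\mathbf D_\sigma$ is the image of $\mathbf D_{\mathrm{id}}$ under an isometry of determinant $\prod_i\operatorname{sgn}(\sigma_i)^{\dim E_i}$. Applying an isometry to one of two maximal isotropic subspaces changes the parity of the dimension of their intersection exactly when the determinant is $-1$. This gives the congruence in part (c).

The exact nullity of $B$ is at most $c\le1$. We show that it equals $c$. This is clear if it is $1$. If it is $0$, let $\mathbf Q$ be the projection onto $\mathbf V$ along $\mathbf D_\sigma$. Then $\mathbf Q=\Phi B^{-1}\mathbf d$, where $\mathbf d$ takes the difference of the stubs on each edge and has a bounded right inverse. So exactly $c$ singular values of $\mathbf Q-\frac12$ fail to be moderate.

Isotropy makes the form $\mathbf J((\mathbf Q-\frac12)\cdot,\cdot)$ skew-symmetric. The non-zero singular values of a complex skew-symmetric matrix come in equal pairs. Hence $c$ is even, so $c=0$. This completes the proof of Proposition \ref{prop:factor}. \qed

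\section{The Proofs of Theorems \ref{th:rank} and \ref{th:det}}\label{sec:proofs}

We return to finite $n$.

\subsection{Assembling the Factors}

Unit factors cause no difficulty, so consider a cyclic factor $C(w,\lambda)$. The singular values of $w(\sigma)-\lambda$ are numbers $|\zeta-\lambda|$, where $\zeta$ is a root of unity of order at most $n$. If $\lambda$ is not a root of unity, the matrix is always invertible.

Let $\lambda$ be a root of unity of order $q$. The nullity is at most the number of cycles of $w(\sigma)$, which is $o(n)$ in probability by (R4). By Nica's theorem \cite{Ni,LP}, the probability that $w(\sigma)$ has two $q$-cycles tends to a positive limit. On this event the new part is singular.

A cyclic factor defined over $\overline{\mathbb Q}$ is well conditioned. This is clear if $|\lambda|\ne1$ or if $\lambda$ is a root of unity. If $\lambda$ is transcendental, an automorphism of $\C$ over $\overline{\mathbb Q}$ lets us replace it by a number off the unit circle. In the remaining case, Baker's theory of linear forms in logarithms \cite{BW} gives $|\lambda^m-1|\geq c\,m^{-C}$ for all $m\geq1$.

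Let $B$ be a linearization of $A$. The filtration makes $B_n^0$ block upper triangular. The factors with $\chi>0$ come first, then the square ones, then those with $\chi<0$. Let $r$ be the sum of $\min(\dim V,\dim E)$ over all factors, and let $M_n$ be the square middle part of $B_n^0$. Deleting the rows of the first part and the columns of the last part leaves only $M_n$ and zeros. So
\begin{equation}\label{eq:upper}
\rank B_n^0\le(n-1)r-\dim\ker M_n .
\end{equation}

Conversely, restrict each diagonal block to the orthogonal complement of its kernel, and project to its range. This gives an invertible block triangular compression of $B_n^0$. So $\rank B_n^0$ is at least the sum of the ranks of the diagonal blocks. By Proposition \ref{prop:factor} and the remarks above, $\rank B_n^0/n\to r$ in probability. The L\"uck approximation theorem, proved for complex coefficients in \cite{JZ}, identifies this limit with $\rk B$.

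If no factor is exceptional, all diagonal blocks a.a.s.\ have full rank, and \eqref{eq:max} follows. If some factor is exceptional, the probability that $M_n$ is singular does not tend to $0$, and \eqref{eq:upper} applies. This proves Theorem \ref{th:rank}.

Now let $A$ be algebraic. On $\mathcal A_n$, outside an event of probability $o(1)$, at most one diagonal block fails to have full rank. The blocks before it are surjective and those after it are injective. The argument for \eqref{eq:upper} then shows that the rank of $B_n^0$ equals the size of the compression. So the smallest non-zero singular value of $B_n^0$ is at least the smallest singular value of the compression. The latter is bounded below by a constant times the product of the smallest non-zero singular values of the diagonal blocks, each truncated at $1$. This proves Theorem \ref{th:det}(a).

\subsection{From Singular Values to Determinants}

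Let $A$ have $D$ columns. Let $\nu=\nu_A$, and let $\nu_n$ give mass $1/n$ to each of the $Dn$ eigenvalues of $(A_n^*A_n)^{1/2}$. By (R4) and the method of moments, $\nu_n\to\nu$ weakly in probability. We need a rate.

\begin{lem}\label{lem:rate}
For every Lipschitz function $\varphi$,
\[ \Big|\mathbb E\int\varphi(s^2)\,d\nu_n-\int\varphi(s^2)\,d\nu\Big|\le Cn^{-1/5}(\|\varphi\|_\infty+\operatorname{Lip}\varphi). \]
\end{lem}

\begin{proof}
All the measures are supported in a fixed interval. Let $p$ be a real polynomial of degree $q\geq1$, and let $\|p\|$ be the supremum of $|p(s^2)|$ on that interval. The words in $p(A^*A)$ have length at most $\ell=O(q)$. Put $G(x)=\prod_{j<\ell}(1-jx)^k$. The formula of \cite[\S2.1]{LP} for the expected number of fixed points gives, for $n\geq\ell$,
\[ \mathbb E\int p(s^2)\,d\nu_n=f(1/n)/G(1/n). \]
Here $f$ is a polynomial of degree at most $m=(k+1)\ell$ with $f(0)=\int p(s^2)\,d\nu$. In particular $|f(1/n)|\le D\|p\|$.

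On $I=[0,1/(2m^2)]$, the Markov brothers' inequality gives $\|f'\|_I\le4m^4\|f\|_I$. Every point of $I$ is within $1/(8m^4)$ of a point $1/n\in I$. Hence $\|f\|_I\le2D\|p\|$. Since also $|1-G(1/n)|\le k\ell^2/n$, the error for $p$ is $O(q^4\|p\|/n)$ whenever $n\geq2m^2$. By Jackson's theorem we can approximate $\varphi$ within $O(\operatorname{Lip}\varphi/q)$. Take $q=\lceil n^{1/5}\rceil$.
\end{proof}

Theorem \ref{th:rank} gives $\nu_n(\{0\})\geq\nu(\{0\})-D/n$. So for $t\geq t_n=n^{-1/20}$, the lemma yields
\[ \mathbb E\,\nu_n((0,t])\le\nu((0,2t])+Cn^{-1/10}. \]
For algebraic $A$ we have $\int_{(0,1]}|\log s|\,d\nu<\infty$ \cite{DL}. In particular $\nu((0,2t_n])\log n\to0$. Therefore, for every fixed $C_1$ and $\eta>0$,
\[ \limsup_n\,\mathbb E\int_{n^{-C_1}}^\eta\nu_n((0,t])\frac{dt}t\le\int_0^\eta\nu((0,2t])\frac{dt}t , \]
and the right side tends to $0$ with $\eta$. When there is no singular value in $(0,n^{-C_1})$,
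\[ \frac1n\log{\det}'A_n=\int_{(0,\infty)}\log\max(s,\eta)\,d\nu_n-\int_{n^{-C_1}}^\eta\nu_n((0,t])\frac{dt}t . \]
The first integral converges in probability to the same integral for $\nu$, because both $\nu_n$ and $\nu_n(\{0\})$ converge. Use part (a) and let $\eta\to0$. This proves Theorem \ref{th:det}(b). \qed

\subsection{The Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
For an integer matrix, $\det'$ is the order of the torsion of the cokernel times the covolumes of the lattices of left and right null vectors. By Theorem \ref{th:rank}, a.a.s.\ these lattices consist of constant functions. So their covolumes are $n^{O(1)}$, and Theorem \ref{th:det}(b) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
Linearize $A_G-\lambda$ as follows. For a vertex $v$ of $G$, let $V_v$ be the space of tuples $(t,(s_h)_h)$, indexed by the half-edges $h$ at $v$, with $\sum s_h=\lambda t$. Put $V=\bigoplus V_v$. Each edge has the space $\C^2$, and the stub at $h$ is $(t,s_h)$ at a tail and $(s_h,t)$ at a head. This pencil has $\chi=0$. It suffices to show that all its factors are square and none is exceptional.

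Consider a subpencil whose vertex space is maximal for its edge spaces. Call $h$ \emph{free} if its edge space is the line $t=0$, and \emph{tied} if it is the line $s_h=0$. The half-edge opposite to a free one is tied, and conversely. Let $v$ have $p$ free half-edges, $q$ tied ones, and $m$ with the full space. Let $\chi_v$ be $\dim V_v'$ minus half the sum of the dimensions of the $d$ edge spaces at $v$. We claim that
\[ \chi_v\le\Big(\frac12-\frac1d\Big)(p-q). \]
\begin{itemize}
\item If some edge space forces $t=0$, then $\dim V_v'=\max(p+m-1,0)$. The claim follows, with equality only if $p=d$ or all the edge spaces vanish.
\item Otherwise $p=0$. If $m\geq1$, then $\chi_v=-(d-m)/2$, with equality only if $m=d$. If $m=0$, then $\chi_v\le1-d/2$, with equality only if $q=d$ and $\lambda=0$.
\end{itemize}
Summing over $v$ gives $\chi\le0$. As $G$ is connected, the pencil is stable unless $\lambda=0$ and $G$ is bipartite. In that case it is the direct sum of two stable pencils, each tied on one side and free on the other.

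A cyclic pencil has a vertex space spanned by vectors with two non-zero stubs. Here a vector with some $t\neq0$ has at least $d\geq3$ of them, so no factor is cyclic. In the stable case the form $ts'-st'$ makes the pencil symplectic. In the bipartite case neither factor is self-dual: the projection of $V$ to the stubs of a tied vertex has dimension $1$, while in the dual it has dimension $d-1$.
\end{proof}

\section{A Matrix with the Wrong Determinant}\label{sec:counter}

We prove Theorem \ref{th:counter}. Name the generators $a,b,a',b',t$, and use the same letters for the permutation operators. Let
\[ A=\begin{pmatrix}1+a&0&0&0&0\\1&1-b&0&0&0\\1&0&2-t&0&0\\0&0&0&1-b'&0\\0&0&1&1&1+a'\end{pmatrix}. \]
This matrix is triangular, so $\rk A=5$ and $\Delta(A)=2$. The idea is that the four exceptional factors create null vectors on short cycles, and $(2-t)^{-1}$ couples them across a distance of order $n$.

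Put $\mathcal K=\ker(1+a)\cap\ker(1-b)^\perp$, and define $\mathcal K'$ in the same way from $a',b'$.

\begin{lem}\label{lem:short}
For every $\epsilon>0$ there is $L$ such that, with probability at least $1-\epsilon$, all of $\mathcal K$ is supported on cycles of $a$ of length at most $L$.
\end{lem}

\begin{proof}
The space $\ker(1+a)$ has a basis of vectors $v_C$, alternately $\pm1$ along an even cycle $C$ of $a$. The \emph{column} of $C$ lists the sums of $v_C$ over the cycles of $b$. Order the even cycles by length. If the conclusion fails, the column of some cycle of length greater than $L$ is spanned by the earlier columns.

With probability tending to $1$ as $L\to\infty$, uniformly in $n$, the following hold for all $L\le\ell\le n$.
\begin{itemize}
\item The permutation $a$ has at most $0.6\log\ell$ even cycles of length at most $\ell$.
\item The permutation $b$ has at least $0.7\log\ell+2$ cycles of length at least $n\ell^{-3/4}$.
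\item The longest cycle $T^*$ of $b$ has length at least $nL^{-1/8}$.
\end{itemize}
Indeed, the two counts have means $\frac12\log\ell+O(1)$ and $\frac34\log\ell+O(1)$, and variances $O(\log\ell)$. Apply Chebyshev's inequality at the points $\log\ell=1.01^j$ and use monotonicity. The last item holds because the cycle of a given point has uniform length.

Condition on such a $b$ and on such a cycle type of $a$. Fill the cycles of $a$ by a uniformly random labelling. Let $C=(x_1,\ldots,x_\ell)$ be an even cycle with $\ell>L$, and split it into the pairs $\{x_{2i-1},x_{2i}\}$. Choose $\lceil0.7\log\ell\rceil$ cycles $T\neq T^*$ of $b$, each of length at least $n\ell^{-3/4}$. For each of them, the number of pairs that meet both $T$ and $T^*$ has mean at least $\ell^{1/8}$, and variance at most a constant times the mean. So with probability $1-O(\ell^{-1/8}\log\ell)$, all these numbers are at least $\ell^{1/8}/2$.

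Now condition on everything except the order within each pair. We chose more cycles $T$ than there are earlier columns. So some non-zero combination $f$ of their indicator functions is orthogonal to every earlier $v_{C'}$. If the column of $C$ is spanned by the earlier ones, then
\[ \sum_i\pm\big(f(x_{2i-1})-f(x_{2i})\big)=0 . \]
The signs are independent and uniform, and at least $\ell^{1/8}/2$ terms are non-zero. By the Erd\H{o}s--Littlewood--Offord inequality \cite{Er}, this has probability $O(\ell^{-1/16})$. The expected number of $\ell$-cycles is $1/\ell$, and $\sum_{\ell>L}\ell^{-17/16}$ tends to $0$.
\end{proof}

With probability bounded away from zero, $a$ has a $2$-cycle $(x\ x')$ inside one cycle of $b$, and $a'$ has a $2$-cycle $(y\ y')$ inside one cycle of $b'$. Then $\delta_x-\delta_{x'}\in\mathcal K$ and $\delta_y-\delta_{y'}\in\mathcal K'$. By Lemma \ref{lem:short} and Markov's inequality, we may also require that $\mathcal K$ and $\mathcal K'$ are supported on disjoint sets $S,S'$ of bounded size. All of this is independent of $t$.

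Let $M:\mathcal K\to\mathcal K'$ be $(2-t)^{-1}$ followed by orthogonal projection. Recall that
\[ ((2-t)^{-1}v)(y)=\sum_{j\geq0}2^{-j-1}v(yt^j). \]
With probability $1/24$, the points $x,y$ lie in one cycle of $t$, while $x'$ and $y'$ lie in two other, distinct cycles. Then $M\ne0$.

The probability that $t^j$ takes a point of $S'$ into $S$ for some $j\le\delta_0n$ is at most $\delta_0|S||S'|$. If this does not happen, then $\|M\|=O(2^{-\delta_0n})$. So for small $\delta_0>0$, with probability bounded away from zero,
\[ 0<\|M\|=O(2^{-\delta_0n}). \]

On this event, take a unit vector $v\in\mathcal K$ orthogonal to $\ker M$. Solve $v+(1-b)f=0$ and $v+(2-t)h=0$. The orthogonal complement of $\mathcal K'$ is $\ker(1-b')+\operatorname{im}(1+a')$. So we can choose $f'\in\ker(1-b')$ and $u$ such that $h+f'+(1+a')u=-Mv$. The vector $\xi=(v,f,h,f',u)$ then satisfies $\|A_n\xi\|\le\|M\|$.

The first component of every vector in $\ker A_n$ lies in $\ker M$. Hence $\xi$ is at distance at least $1$ from $\ker A_n$. It follows that $A_n$ has a non-zero singular value that is $O(2^{-\delta_0n})$. For fixed $\eta>0$ we get
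\[ \frac1n\log{\det}'A_n\le\int_{(0,\infty)}\log\max(s,\eta)\,d\nu_n-\delta_0\log2+o(1). \]
The integral converges in probability to a limit that tends to $\log2$ as $\eta\to0$. Theorem \ref{th:counter} follows. \qed

\section{Open problems}\label{sec:open}

\begin{itemize}
\item The counterexample depends on short cycles. Does Theorem \ref{th:det}(b) hold for every algebraic $A$, with no restriction on the rank, if the lift is conditioned to have girth tending to infinity?
\item Can the exponent in Theorem \ref{th:det}(a) be made explicit and independent of $\epsilon$?
\item Corollary \ref{cor:regular} implies that the new characteristic polynomial of a random lift of a regular graph a.a.s.\ has no factor of bounded degree over $\mathbb Q$. Are the new eigenvalues a.a.s.\ simple?
\item For an integer matrix $A$, what is the limit law of the $p$-part of the cokernel of $A_n$? For regular graphs this is answered in \cite{Me}.
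\item Do Theorems \ref{th:rank} and \ref{th:det} have analogues for random covers of a closed surface?
\end{itemize}

\end{document}
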